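# Separable Manifolds Without Smooth Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The categories of smooth spaces due to Chen, Frölicher, Sikorski, Smith, and Souriau agree on finite-dimensional manifolds. We show that they disagree completely on separable Banach manifolds. There is a separable reflexive Banach space $X$ such that every connected Hilbert manifold has a smooth structure, modelled on $X$, with no non-constant smooth function and no non-zero differential form of positive degree. In particular, de Rham's theorem fails for separable reflexive manifolds. The cause is local: we construct a germ of a smooth function with no global representative, answering a question of Belitskii and Rayskin. We then show that such germs are the only obstruction.

## 1. Introduction

This paper carries the comparison of categories of smooth spaces into infinite dimensions. Stacey [Sta] arranged the categories of Chen, Frölicher, Sikorski, Smith, and Souriau in a single diagram of functors, with Frölicher spaces in the middle. Chen and Souriau describe a space by the smooth maps into it. Sikorski and Smith describe it by its global smooth functions. Frölicher asks that the two descriptions determine each other.

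For finite-dimensional manifolds nothing depends on the choice. However, much of the motivation for these categories was to extend calculus, and especially de Rham theory, beyond finite dimensions. This suggests two tests.

1. Do the five categories agree on Banach manifolds?
2. Does de Rham's theorem hold for Banach manifolds?

To keep general topology out of the matter, all our manifolds are separable and metrisable.

Both answers are positive when smooth partitions of unity exist; see [KM, §34], and [Kih] for the corresponding homotopy theory. Such partitions do not exist on $C[0,1]$, nor on $\ell^p$ unless $p$ is an even integer [Kur, BF]. There have been several ways round this. Piech [Pie] weakened the notion of differentiability. Lempert [Lem] proved vanishing theorems for holomorphic functions on domains in certain Banach spaces. Belitskii and Rayskin [BR1, BR2] found a substitute for bump functions on $C[0,1]$, and asked whether every smooth germ on a Banach space has a global representative.

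Our answer to both questions is negative, in a very strong form.

**Theorem A.** *There is a separable reflexive Banach space $X$ with the following property. Every connected separable metrisable topological manifold modelled on $\ell^2$ has a smooth structure, modelled on $X$, for which every smooth covariant tensor field of positive degree is zero. In particular, every smooth function is constant.*

Such a manifold $M$ can be contractible, or have the homotopy type of any connected countable complex. Its de Rham cohomology is always that of a point. It has no non-constant smooth map to any Banach space. The five categories see it as follows.

| Category | What is seen of $M$ |
|---|---|
| Chen, Souriau | the whole smooth structure |
| Sikorski, Smith | a topological space with only the constant functions |
| Frölicher | an indiscrete space |

This happens even though $M$ has partitions of unity of class $C^1$. The source of the collapse is the following.

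**Theorem B.** *There is a smooth real function, defined near the origin of a separable reflexive Banach space, which does not agree near the origin with any smooth function on the whole space.*

Say that a Banach space has *extendable germs* if it carries no such function. Our third result says that this local property decides both questions.

**Theorem C.** *Let $X$ be a separable Banach space isomorphic to $X\times X$ and to $X\times\mathbb R$. The following are equivalent.*

1. *$X$ has extendable germs.*
2. *Every manifold modelled on $X$ is a Frölicher space.*
3. *Smooth functions separate the points of every manifold modelled on $X$.*
4. *De Rham's theorem holds for every manifold modelled on $X$.*
5. *$H^q(M,\Omega^k)=0$ for every such manifold $M$, all $q\ge1$, and all $k\ge0$.*

Here is the route we shall take. Section 2 recalls how a manifold is viewed as a smooth space. Section 3 proves a maximum principle for a second-order operator that only sees far-out coordinates. Its ancestors are the proofs that various Banach spaces have no smooth bump functions [Kur, BF, DGZ].

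Section 4 is the heart of the paper. We use that operator to attach a number to each germ of a certain kind. The number vanishes whenever the germ extends to a large ball, and it equals $1$ for the kernel $e^{i\langle x,\xi\rangle}$. This gives Theorem B.

In Section 5 we use this kernel to glue an increasing sequence of balls, and prove Theorem A. The shape of the construction is borrowed from complex analysis, where increasing unions of balls can fail to be Stein [For], and can even have no non-constant holomorphic functions [BTF].

Section 6 proves Theorem C by adapting the theory of soft sheaves [God]. Section 7 records what we do not know.

Throughout, "smooth" means $C^\infty$ in the sense of Fréchet, and Banach spaces are real unless we say otherwise.

## 2. Manifolds as Smooth Spaces

**Definition 2.1.** An *$X$-manifold* is a smooth manifold modelled on the Banach space $X$ whose topology is separable and metrisable. A *covariant tensor field* of degree $k$ is given in each chart by a smooth map into the bounded $k$-linear forms on $X$. The alternating ones form the sheaf $\Omega^k$.

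We need two standard facts [KM, Chapter I and §12].

- A curve in a Banach space is smooth if its composite with every bounded linear functional is smooth.
- A map between open subsets of Banach spaces is smooth if it takes smooth curves to smooth curves.

It follows that the Chen or Souriau structure of a manifold determines its smooth structure; compare [Hai]. It also follows that the functions which are smooth along all smooth curves are the ordinary smooth functions. So only one half of Frölicher's compatibility condition is in doubt.

**Definition 2.2.** A manifold $M$ *is a Frölicher space* if a map $c\colon\mathbb R\to M$ is smooth whenever $f\circ c$ is smooth for all smooth $f\colon M\to\mathbb R$.

**Remark 2.3.** A space with a smooth bump function has extendable germs. So does $C(K)$, for $K$ compact: one precomposes with $x\mapsto\theta\circ x$, where $\theta\colon\mathbb R\to\mathbb R$ is smooth, uniformly small, and equal to the identity near $0$. This observation is from [BR1], where $C^k[0,1]$ is also treated.

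## 3. A Maximum Principle

Let $E=\ell^{3/2}$, so that $E^*=\ell^3$. We write $e_n$ for the unit vectors in either space. Fix a free ultrafilter on $\mathbb N$ and write $\operatorname{Lim}$ for the limit along it.

**Definition 3.1.** For a smooth function $Q$ of $(x,\eta)\in E\times E^*$, and possibly of other variables, put
$$DQ=\operatorname{Lim}_n\ \partial_{x_n}\partial_{\eta_n}Q .$$

Thus $DQ$ is obtained by applying a fixed bounded linear functional to the second derivative of $Q$. Hence $DQ$ is smooth, and $D$ commutes with differentiation and with integration over parameters.

For $x_0\in E$ and $T>0$, let
$$\mathcal C(x_0,T)=\{(t,x,\eta): 0\le t\le T,\ \|x-x_0\|^{3/2}\le 2t,\ \|\eta\|^3\le 2t\}.$$
This is a closed bounded convex subset of the reflexive space $\mathbb R\times E\times E^*$.

We shall use Stegall's variational principle [Ste]. It says that if a continuous function on such a set is bounded above, then there are arbitrarily small linear functionals whose addition makes it attain its supremum.

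**Proposition 3.2.** *Let $Q$ be a smooth complex-valued function on a neighbourhood of $\mathcal C=\mathcal C(x_0,T)$ with $\partial_tQ+DQ=0$. Then*
$$|Q(0,x_0,0)|\le\sup\{|Q(T,x,\eta)|:(T,x,\eta)\in\mathcal C\}.$$

*Proof.* We may multiply $Q$ by a constant and take the real part. So assume that $Q$ is real, and suppose for a contradiction that $c=Q(0,x_0,0)$ exceeds the supremum $S$ of $Q$ on the face $t=T$.

Put $G=\min(Q,c)$ and choose $\epsilon>0$ with $2\epsilon T<c-S$. By Stegall's principle there is a linear functional $\lambda$, with $|\lambda(1,0,0)|<\epsilon/2$ and $2\sup_{\mathcal C}|\lambda|<\epsilon T$, such that $G+\epsilon t+\lambda$ attains its maximum on $\mathcal C$ at some point $P=(t,x,\eta)$. Comparison with $(0,x_0,0)$ gives $G(P)>S$. Hence $t<T$.

For small $h>0$ consider the points
$$P_n^\pm=(t+h^3,\ x\pm h^2e_n,\ \eta\pm he_n).$$
As $n\to\infty$,
$$\|x-x_0\pm h^2e_n\|^{3/2}\to\|x-x_0\|^{3/2}+h^3,\qquad \|\eta\pm he_n\|^3\to\|\eta\|^3+h^3 .$$
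So $P_n^\pm\in\mathcal C$ for large $n$. The fourth derivative of $Q$ is bounded near $P$. Taylor's formula therefore gives, uniformly in $n$,
$$\tfrac12\big(Q(P_n^+)+Q(P_n^-)\big)=Q(P)+h^3(\partial_tQ+\partial_{x_n}\partial_{\eta_n}Q)(P)+\tfrac12h^2\partial_{\eta_n}^2Q(P)+O(h^4).$$

The coefficient of $h^3$ tends to zero along the ultrafilter, by hypothesis. The coefficient of $h^2$ tends to zero because $A(e_n,e_n)\to0$ for every bounded bilinear form $A$ on $\ell^3$. To see this, let $J\subset\mathbb N$ be finite, let $\theta_n$ be the sign of $A(e_n,e_n)$, and average over independent random signs $\sigma_n$:
$$\sum_{n\in J}|A(e_n,e_n)|=\mathbb E\,A\Big(\sum_{n\in J}\sigma_ne_n,\ \sum_{n\in J}\sigma_n\theta_ne_n\Big)\le\|A\|\,|J|^{2/3}.$$

So there is a constant $C$ such that, for each small $h$, there are arbitrarily large $n$ for which one of the two signs gives $G(P_n^\pm)\ge G(P)-Ch^4$. The vectors $e_n$ are weakly null, so $\epsilon t+\lambda$ increases by at least $\epsilon h^3/2$ from $P$ to $P_n^\pm$ when $n$ is large. For small $h$ this contradicts the maximality of $P$. ∎

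## 4. A Germ That Does Not Extend

### 4.1 The Germ

On the complex space $\ell^3_{\mathbb C}$ define the weight
$$\mu(\xi)=\exp\big(\|\operatorname{Im}\xi\|+\|\xi\|^{1/2}\big).$$
It satisfies $\mu(\xi+\xi')\le\mu(\xi)\mu(\xi')$. Let $Y$ be the Banach space of entire functions $F$ on $\ell^3_{\mathbb C}$ for which $\|F\|=\sup|F|/\mu$ is finite.

By Cauchy's estimates, the $k$th derivative of $F\in Y$ at $\xi$ is bounded by $C_k\|F\|\mu(\xi)$. In particular, the operators $\partial_{\xi_n}$ are uniformly bounded on $Y$. If $O\subseteq E$ is open, a smooth map $u\colon O\to Y$ defines a smooth function $u(x,\xi)$, and we put
$$Du(x,\xi)=\operatorname{Lim}_n\ \partial_{x_n}\partial_{\xi_n}u(x,\xi).$$
By Montel's theorem, the pointwise ultralimit of a bounded sequence in $Y$ lies in $Y$. So $Du$ is the composite of the derivative $u'$ with a fixed bounded operator $L(E,Y)\to Y$, and is again a smooth map $O\to Y$.

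The two uses of $D$ are related by the chain rule. For $\xi_0\in\ell^3_{\mathbb C}$ and $\zeta\in\mathbb C$,
$$D\big[u(x,\xi_0+\zeta\eta)\big]=\zeta\,(Du)(x,\xi_0+\zeta\eta).\tag{1}$$

Let $B$ be the open unit ball of $E$. Our germ will come from the map
$$\phi\colon B\to Y,\qquad \phi(x,\xi)=e^{i\langle x,\xi\rangle}.$$
Its $k$th derivative in the directions $v_1,\dots,v_k$ is
$$i^k\langle v_1,\xi\rangle\cdots\langle v_k,\xi\rangle\, e^{i\langle x,\xi\rangle}.\tag{2}$$
For unit vectors $v_j$, this has norm at most $A_k=\sup_{r\ge0}r^ke^{-\sqrt r}$. Taylor's formula then shows that $\phi$ is smooth.

If $a$ is a smooth scalar function on $B$, then $\partial_{x_n}\partial_{\xi_n}(a\phi)=ia\phi+ix_n\partial_{x_n}(a\phi)$. Since $x_n\to0$, we obtain
$$D(a\phi)=ia\phi.\tag{3}$$

### 4.2 An Invariant

We shall exponentiate $D$. It is not obvious that this is possible, since our maps are only smooth. The maximum principle supplies the estimates.

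**Lemma 4.1.** *Let $u\colon O\to Y$ be smooth. The series*
$$U_wu=\sum_{k\ge0}\frac{w^k}{k!}D^ku$$
*defines a smooth map $\mathbb R\times O\to Y$ with $\partial_wU_wu=DU_wu$. Suppose that $0<s\le\frac12$, that the closed ball of radius $(2s)^{2/3}$ about $x_0$ lies in $O$, and that $\|u\|\le L$ on this ball. Then*
$$\|U_wu(x_0)\|\le L\exp\sqrt{|w|/s}\qquad(w\in\mathbb R).\tag{4}$$

*Proof.* Fix $\xi_0$ and $k\ge1$. Let $Q(t,x,\eta)$ be the coefficient of $\zeta^k$ in the formal power series
$$\sum_{j\ge0}\frac{(s-t)^j\zeta^j}{j!}\,(D^ju)(x,\xi_0+\zeta\eta).$$
Only the terms with $j\le k$ contribute, so $Q$ is smooth. By (1), $\partial_tQ+DQ=0$. Moreover,
$$Q(0,x_0,0)=s^kD^ku(x_0,\xi_0)/k! .$$

On the face $t=s$ of $\mathcal C(x_0,s)$ we have $\|\eta\|\le1$, and $Q$ is the coefficient of $\zeta^k$ in $u(x,\xi_0+\zeta\eta)$. Cauchy's estimate on the circle $|\zeta|=k$ bounds this by $L\mu(\xi_0)e^{2k}k^{-k}$. Proposition 3.2 now gives
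$$\|D^ku(x_0)\|\le L\,(e^2/s)^k.$$

The same estimate applies to each iterated directional derivative of $u$. These commute with $D$, and those of a given order in unit directions are locally uniformly bounded. Hence the series for $U_wu$ converges locally uniformly, as does each of its derivatives. This proves the first assertion.

For the second, put $\zeta=w/s$ and apply Proposition 3.2 to
$$Q(t,x,\eta)=(U_{(s-t)\zeta}u)(x,\xi_0+\zeta\eta).$$
This satisfies the equation by (1), and $Q(0,x_0,0)=U_wu(x_0,\xi_0)$. As $\zeta\eta$ is real, on the face $t=s$ we have
$$|Q|=|u(x,\xi_0+\zeta\eta)|\le L\mu(\xi_0)e^{\sqrt{|\zeta|}}.\qquad∎$$

We may apply (4) to the maps $D^ju$ and their derivatives. This shows that each derivative of $U_wu(x)$ with respect to $(w,x)$ is bounded, locally in $x$, by an expression $C\exp(c\sqrt{|w|})$. The exponent $\frac12$ is small enough to be beaten by an entire function of exponential type. Fix an entire function $\kappa$ on $\mathbb C$ with
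$$|\kappa(\zeta)|\le C\exp\big(\tfrac14|\operatorname{Im}\zeta|-|\zeta|^{2/3}\big),\qquad\int_{\mathbb R}\kappa=1.\tag{5}$$
For example, take a multiple of $\prod_j(\sin(a_j\zeta)/a_j\zeta)^2$, where $a_j$ is proportional to $j^{-4/3}$ and $\sum a_j=\frac18$. The estimate follows from $|\sin z/z|\le e^{|\operatorname{Im}z|}\min(1,1/|z|)$.

**Definition 4.2.** For a smooth $Y$-valued map $u$ defined near $0\in E$, put
$$q(u)=\int_{\mathbb R}\kappa(w)e^{-iw}\,(U_wu)(0,0)\,dw .$$

This is linear in $u$ and depends only on the germ of $u$. By (3) we have $U_w(a\phi)=e^{iw}a\phi$, so
$$q(a\phi)=a(0).\tag{6}$$
By (4), for each $r\in(0,1)$ there is a constant $C(r)>0$ such that
$$|q(u)|\le C(r)\sup_{\|x\|\le r}\|u(x)\|\tag{7}$$
whenever $u$ is smooth on a neighbourhood of that closed ball.

Informally, $q$ measures the part of $u$ that behaves like $\phi$ in far-out coordinates. The maximum principle carries this part outwards. At a large enough radius it would have too great an exponential type to lie in $Y$. The next lemma makes this precise.

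**Lemma 4.3.** *If $u$ is smooth on the ball $\|x\|<5$, then $q(u)=0$.*

*Proof.* Define
$$Q(t,x,\eta)=\iint_{\mathbb R^2}\kappa(\zeta)\kappa(w)e^{-iw}\,(U_{w-t\zeta}u)(x,\zeta\eta)\,dw\,d\zeta .$$
Locally in $(t,x,\eta)$, each derivative of the last factor is bounded by $C\exp(c\sqrt{|w|}+c\sqrt{|\zeta|})$. By (5), $Q$ is smooth and may be differentiated under the integral sign. By (1), $\partial_tQ+DQ=0$. Also $Q(0,0,0)=q(u)$.

On $\mathcal C(0,4)$ we have $\|x\|\le4$ and $\|\eta\|\le2$. By Proposition 3.2 it suffices to show that $Q(4,x,\eta)=0$ for such $x$ and $\eta$. Replacing $w$ by $w+4\zeta$ gives
$$Q(4,x,\eta)=\int_{\mathbb R}e^{-iw}\int_{\mathbb R}\kappa(\zeta)\kappa(w+4\zeta)e^{-4i\zeta}\,(U_wu)(x,\zeta\eta)\,d\zeta\,dw .$$

Fix $w$. The inner integrand is entire in $\zeta$. When $\operatorname{Im}\zeta=-y\le0$, its four factors are bounded by constant multiples of
$$e^{y/4-|\zeta|^{2/3}},\qquad e^{y},\qquad e^{-4y},\qquad e^{2y+\sqrt{2|\zeta|}},$$
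respectively. Their product is $\exp(-3y/4-|\zeta|^{2/3}+\sqrt{2|\zeta|})$. We may therefore move the contour to $\operatorname{Im}\zeta=-y$ and let $y\to\infty$. The inner integral is zero. ∎

### 4.3 Reflexivity

It remains to replace $Y$ by a better space.

**Lemma 4.4.** *There is a separable reflexive Banach space $Y_0$, continuously included in $Y$, such that $\phi$ is a smooth map from $B$ into the closed unit ball of $Y_0$.*

*Proof.* Let $S_k\subset Y$ be the set of functions (2) with $x\in B$ and $\|v_j\|\le1$. The map $F\mapsto F/\mu$ embeds $Y$ isometrically in the bounded functions on $\ell^3_{\mathbb C}$. By Grothendieck's criterion [Gro], $S_k$ is relatively weakly compact provided that, for all sequences $F_m\in S_k$ and $\xi_l\in\ell^3_{\mathbb C}$, the two iterated limits of $F_m(\xi_l)/\mu(\xi_l)$ agree whenever both exist.

In checking this we may pass to subsequences. If $\|\xi_l\|\to\infty$, then the expression tends to zero uniformly in $m$. Otherwise we may assume that $\mu(\xi_l)$ converges, that $\xi_l$ converges weakly, and that the vectors $x,v_1,\dots,v_k$ defining $F_m$ converge weakly. The two limits then agree, because (2) is separately weakly continuous in $\xi$ and in $(x,v_1,\dots,v_k)$.

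The set $S=\bigcup_k(2^kA_k)^{-1}S_k$ is also relatively weakly compact, as its $k$th piece lies in the ball of radius $2^{-k}$. By the theorem of Davis, Figiel, Johnson, and Pełczyński [DFJP], $S$ lies in the closed unit ball of a reflexive space $Y_0$ continuously included in $Y$.

That ball is weakly compact, hence closed, in $Y$. So the integral form of Taylor's formula shows that the first-order remainder of each derivative of $\phi$ is $O(\|h\|^2)$ in the norm of $Y_0$. Thus $\phi$ is smooth into $Y_0$, and it takes values in the unit ball because $A_0=1$. Finally, replace $Y_0$ by the closed span of $\phi(B)$, which is separable. ∎

Put $Z=Y_0^*$, so that $Z^*=Y_0$. Enlarge $C(r)$ by the norm of the inclusion $Y_0\to Y$. Then (6), (7), and Lemma 4.3 give the result on which the rest of the construction depends.

**Proposition 4.5.** *Let $u\colon\{\|x\|<5\}\to Z^*$ and $a\colon B\to\mathbb R$ be smooth. For every $r\in(0,1)$,*
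$$|a(0)|\le C(r)\sup_{\|x\|\le r}\|u(x)+a(x)\phi(x)\|_{Z^*}.\qquad∎$$

*Proof of Theorem B.* Define $f(x,z)=\langle z,\phi(x)\rangle$ on $B\times Z$. Suppose that a smooth function $F$ on $E\times Z$ agrees with $f$ near the origin. Then $u(x)=-\partial_zF(x,0)$ is a smooth map $E\to Z^*$, and $u+\phi=0$ near $0$. This contradicts Proposition 4.5 with $a=1$. ∎

## 5. Manifolds Without Functions

Let $H=\ell^2$, and let $W_1,W_2,\dots$ be copies of $E\oplus Z$. Our model space is
$$X=H\oplus X',\qquad X'=W_1\oplus W_2\oplus\cdots,$$
where all sums carry the $\ell^2$-norm. It is separable and reflexive. We write its points as $(h,p)$, where $p=(x_m,z_m)_{m\ge1}$. The subspaces
$$T_k=H\oplus W_1\oplus\dots\oplus W_{k-1}$$
have dense union.

### 5.1 The Construction

Fix a non-empty connected open set $N\subseteq H$. Let $\mathcal V$ be the countable family of the following vector fields on $N\times X'$.

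1. The constant fields given by a countable dense subset of the unit ball of each $W_j$.
2. The fields $\beta(h)e_n$. Here $\beta$ runs through a countable set of smooth Lipschitz functions, each supported in a closed ball inside $N$, with no common zero in $N$.

All these fields are complete. Choose a sequence $v_1,v_2,\dots$ in $\mathcal V$ in which every member occurs infinitely often and $v_m$ takes values in $T_m$. Define
$$R_1=2,\qquad K_m=m\,C\Big(\frac1{mR_m}\Big),\qquad R_{m+1}=(6+K_m)R_m,$$
and put $M_m=N\times\{\|p\|<R_m\}$.

On the cylinder $\{\|x_m\|<R_m\}$ in $N\times X'$ we have the smooth function
$$c_m=K_m\,\langle z_m,\phi(x_m/R_m)\rangle .$$
Let $\iota_m(P)$ be the point reached from $P$ by following $v_m$ for time $c_m(P)$. The flow of $v_m$ does not change the $W_m$-component, so it preserves $c_m$. Hence $\iota_m$ is a diffeomorphism of the cylinder onto itself.

On $M_m$ we have $|c_m|\le K_mR_m$. So $\iota_m$ restricts to an open embedding $M_m\to M_{m+1}$, on whose image $\|p\|<(1+K_m)R_m$. Let $M$ be the direct limit of
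$$M_1\xrightarrow{\iota_1}M_2\xrightarrow{\iota_2}M_3\to\cdots .$$

**Lemma 5.1.** *$M$ is an $X$-manifold and is homotopy equivalent to $N$.*

*Proof.* The open charts $M_m$ increase and cover $M$. So $M$ is a smooth manifold which is Hausdorff and second countable.

Suppose that $A\subset M_m$ is closed in $N\times X'$ and that $\sup_A\|p\|<R_m$. Then $A$ lies in a closed cylinder $\{\|x_m\|\le R\}$ with $R<R_m$, and $\iota_m$ maps this cylinder homeomorphically onto itself. So $\iota_m(A)\subset M_{m+1}$ has the corresponding two properties. By induction, $A$ is closed in $M$. This applies to small closed balls, so $M$ is regular, and hence metrisable.

Scaling the flow time shows that $\iota_m\colon M_m\to M_{m+1}$ is homotopic to the inclusion, which is a homotopy equivalence. Thus $M_1\to M$ is a weak homotopy equivalence. A weak equivalence between metrisable Banach manifolds is a homotopy equivalence [Pal]. ∎

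### 5.2 The Vanishing of Tensors

**Proposition 5.2.** *Every smooth covariant tensor field on $M$ of degree $d\ge1$ is zero.*

*Proof.* Let $\omega$ be such a field and let $\omega_m$ be its expression in the chart $M_m$. Then $\omega_m=\iota_m^*\omega_{m+1}$.

It is enough to show, for every $k$, that $\omega_k$ pulls back to zero on $M_k\cap T_k$. Indeed, the maps $\iota_l$ with $l<k$ preserve $T_k$. So it will follow that $\omega_j$ pulls back to zero on $M_j\cap T_k$ for all $k\ge j$, and then $\omega_j=0$ by continuity.

Fix $P\in M_k\cap T_k$. Fix also a $(d-1)$-tuple $\mathbf w$ of unit vectors in $T_k$, and a field $v\in\mathcal V$ with values in $T_k$. The vectors $v(P)$ span a dense subspace of $T_k$, so it suffices to prove that
$$\omega_k(P)(v(P),\mathbf w)=0 .$$

Choose $\rho>0$ and $L$ so that the closed ball of radius $\rho$ about $P$ lies in $M_k$ and $\|\omega_k\|\le L$ on it. Take any $m\ge k$ with $v_m=v$ and $1/m\le\rho$, and put $r=1/(mR_m)$.

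For $x\in E$, let $P_x$ be obtained from $P$ by setting its $x_m$-coordinate equal to $R_mx$. If $\|x\|<5$, then $P_x\in M_{m+1}$. Regarding $Z$ as the second summand of $W_m$, we can therefore define smooth maps $u$ and $a$ on this ball by
$$\langle z,u(x)\rangle=\omega_{m+1}(P_x)(z,\mathbf w),\qquad a(x)=K_m\,\omega_{m+1}(P_x)(v(P_x),\mathbf w).$$

Now let $\|x\|\le r$, so that $P_x$ is within $\rho$ of $P$. For $k\le l\le m$ the $z_l$-coordinate of $P_x$ is zero. Hence $c_l(P_x)=0$ and $\iota_l(P_x)=P_x$, and the derivative of $\iota_l$ at $P_x$ is
$$y\mapsto y+\big(c_l'(P_x)y\big)\,v_l(P_x).$$
The function $c_l$ depends only on the $W_l$-component. So all these derivatives fix $T_k$ pointwise, and those with $l<m$ also fix $W_m$ pointwise. The one with $l=m$ sends $z\in Z$ to $z+K_m\langle z,\phi(x)\rangle\,v(P_x)$. Therefore
$$\omega_k(P_x)(z,\mathbf w)=\langle z,\ u(x)+a(x)\phi(x)\rangle,\qquad a(0)=K_m\,\omega_k(P)(v(P),\mathbf w).$$

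The first equation shows that $\|u+a\phi\|\le L$ for $\|x\|\le r$. By Proposition 4.5, $|a(0)|\le C(r)L$. Since $K_m=mC(r)$, the second equation gives
$$|\omega_k(P)(v(P),\mathbf w)|\le L/m.$$
As $m$ can be arbitrarily large, the result follows. ∎

*Proof of Theorem A.* We use three results from infinite-dimensional topology.

- Every separable metrisable $\ell^2$-manifold is homeomorphic to an open subset of $\ell^2$ [Hen].
- Every infinite-dimensional separable Banach space is homeomorphic to $\ell^2$ [Kad].
- Homotopy equivalent separable metrisable $\ell^2$-manifolds are homeomorphic [HS].

By the first, the given manifold is homeomorphic to some $N$ as above. By the other two and Lemma 5.1, it is homeomorphic to $M$. Proposition 5.2 shows that the tensor fields vanish. In particular $df=0$ for every smooth function $f$, so $f$ is constant. ∎

**Remark 5.3.**

1. Taking $N\simeq S^1$ gives a manifold with $H^1(M;\mathbb R)=\mathbb R$ and no non-zero $1$-form, closed or otherwise.
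2. A separable reflexive space has a $C^1$ bump function [DGZ]. So $M$ has $C^1$ partitions of unity [BF], and its $C^1$ functions separate points.

## 6. When the Categories Agree

We now prove Theorem C. Until Section 6.3, $X$ is a separable Banach space with extendable germs, $X\cong X\times X$, and $M$ is an $X$-manifold.

Germs of $k$-forms on $X$ also extend. Given a form $\alpha$ near $a$, extend the germ of $\alpha(x)(v_1,\dots,v_k)$ at $(a,0,\dots,0)\in X^{k+1}$ to a global function $F$. The alternation of $\partial_{v_1}\cdots\partial_{v_k}F(x,0,\dots,0)$ is then a global form agreeing with $\alpha$ near $a$.

### 6.1 Extension from Closed Sets

The zero sets of smooth functions will play the part that compact sets play in finite dimensions.

**Definition 6.1.** A closed subset $A\subseteq M$ is *admissible* if every point of $M$ has a neighbourhood in which $A$ is the zero set of a smooth function. A *cell* is a closed subset of $M$ which some chart maps onto a closed ball.

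Admissible sets are closed under finite unions and intersections, and so are the global zero sets in $X$.

A closed ball in $X$, with centre $a$ and radius $r\ge0$, is the zero set of $\sum_n2^{-n}\theta(\xi_n(x-a))$. Here the $\xi_n$ are unit functionals with $\|x\|=\sup_n\xi_n(x)$, and $\theta\ge0$ is bounded, has bounded derivatives of every order, and vanishes exactly on $(-\infty,r]$. So cells and closed discrete sets are admissible. As $M$ is regular, each point is interior to arbitrarily small cells.

For a sheaf $\mathcal F$, let $\mathcal F(A)$ denote the sections of its restriction to $A$. Since $M$ is metrisable, each such section extends to a neighbourhood of $A$ [God, II.3.3]. Sections over two closed sets can be glued if they agree on the intersection.

**Proposition 6.2.** *If $A\subseteq M$ is admissible, then $\Omega^k(M)\to\Omega^k(A)$ is surjective.*

*Proof.* Let $\alpha$ be a form defined near $A$. We proceed in three steps.

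*Step 1: $M=X$, and $A=g^{-1}(0)$ for a smooth function $g$ on $X$.* For $a\in A$, let $\rho(a)$ be the supremum of the radii, at most $1$, of balls about $a$ on which $\alpha$ is defined and agrees with a global form. This function is positive and $1$-Lipschitz.

Choose points $a_j\in A$ so that the interiors of the closed balls $D_j$, with centre $a_j$ and radius $r_j=\rho(a_j)/10$, cover $A$. Choose global forms $\alpha_j$ agreeing with $\alpha$ within distance $9r_j$ of $a_j$.

Call $j$ and $l$ *neighbours* if $\|a_j-a_l\|\le2(r_j+r_l)$. In that case the Lipschitz property gives $r_l\le\frac32r_j$, so $\alpha_j=\alpha$ on $D_l$. Otherwise a linear functional strictly separates $D_j$ from $D_l$.

Hence, for each $s$, there are smooth functions $\psi_1,\dots,\psi_s$ such that $\psi_j=1$ on $D_j$, and $\psi_j=0$ on each $D_l$ with $l\le s$ not a neighbour of $j$. The global form
$$\beta_s=\sum_{j\le s}\psi_j\prod_{i<j}(1-\psi_i)\,\alpha_j$$
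equals $\alpha$ on $D_1\cup\dots\cup D_s$.

Let $\chi\colon\mathbb R\to\mathbb R$ be smooth, compactly supported, and equal to $1$ near $0$. Put
$$\beta=\beta_1+\sum_{s\ge1}\chi(sg)\,(\beta_{s+1}-\beta_s).$$
The sum is locally finite off $A$, because of the factors $\chi(sg)$. Each point of $A$ has a neighbourhood on which $\beta_s=\alpha$ for all large $s$, and on which the finitely many remaining factors $\chi(sg)$ equal $1$. So $\beta$ is smooth and agrees with $\alpha$ near $A$.

*Step 2: $M=X$, and $A$ is admissible.* The germs of the local defining functions of $A$ extend to $X$. So we can cover $X$ by the interiors of closed balls $D_1,D_2,\dots$ such that each $A\cap D_n$ is a global zero set. Put $S_n=D_1\cup\dots\cup D_n$.

Suppose that a global form $\gamma_n$ agrees with $\alpha$ near $A\cap S_n$; we start with $S_0=\emptyset$ and $\gamma_0=0$. Then $\gamma_n$ over $S_n$ and $\alpha$ over $A\cap D_{n+1}$ glue to a section over the global zero set $S_n\cup(A\cap D_{n+1})$. By Step 1 this extends to a global form $\gamma_{n+1}$. The sequence $(\gamma_n)$ is locally eventually constant, and its limit extends $\alpha$.

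*Step 3: the general case.* Cover $M$ by the interiors of cells $D_1,D_2,\dots$, and put $A_n=A\cup D_1\cup\dots\cup D_n$. Suppose that $\alpha$ has been extended to $\Omega^k(A_n)$. In the chart of $D_{n+1}$, the set $A_n\cap D_{n+1}$ is an admissible subset of $X$. By Step 2 the section over this set extends over $D_{n+1}$, and gluing gives a section over $A_{n+1}$. In the limit we obtain a global form. ∎

### 6.2 Consequences

**Corollary 6.3.** *$M$ is a Frölicher space.*

*Proof.* Suppose that $f\circ c$ is smooth for every smooth $f$. We first show that $c$ is continuous. If it is not, there are $t_n\to t$ such that the points $c(t_n)$ stay outside a neighbourhood of $c(t)$.

If these points have a cluster point, Proposition 6.2 gives a smooth function separating it from $c(t)$. If they have none, they form an infinite closed discrete set, and Proposition 6.2 gives a smooth function unbounded on it. Either function contradicts the continuity of $f\circ c$.

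Now take a cell with $c(t)$ in its interior. Every linear coordinate on it extends to a smooth function on $M$. So, in the chart, the composite of $c$ with every bounded linear functional is smooth near $t$. Hence $c$ is smooth. ∎

**Corollary 6.4.** *$H^q(M,\Omega^k)=0$ for all $q\ge1$ and $k\ge0$.*

*Proof.* Call a sheaf $\mathcal F$ *weakly soft* if $\mathcal F(M)\to\mathcal F(A)$ is surjective for every admissible $A$. Flabby sheaves are weakly soft, and so is $\Omega^k$.

Let $0\to\mathcal F\to\mathcal G\to\mathcal H\to0$ be exact, with $\mathcal F$ weakly soft. We claim that $\mathcal G(A)\to\mathcal H(A)$ is surjective for every admissible $A$, including $A=M$.

Given $\sigma\in\mathcal H(A)$, cover $M$ by the interiors of cells $D_n$ such that $\sigma$ lifts over each $A\cap D_n$. Suppose that we have a lift over $A\cap(D_1\cup\dots\cup D_n)$. It differs from the lift over $A\cap D_{n+1}$ by a section of $\mathcal F$ over the overlap, which is admissible. Extend that section, use it to correct the second lift, and glue. Induction proves the claim.

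It follows that $\mathcal H$ is weakly soft whenever $\mathcal G$ is. Taking $\mathcal G$ flabby, we get $H^1(M,\mathcal F)=0$ and $H^{q+1}(M,\mathcal F)\cong H^q(M,\mathcal H)$ for $q\ge1$. The result follows by induction on $q$. ∎

### 6.3 The Equivalence

*Proof of Theorem C.* The two corollaries show that (1) implies (2) and (5).

If (5) holds, the Poincaré lemma on balls makes $\Omega^\bullet$ an acyclic resolution of the constant sheaf $\mathbb R$. On a metrisable manifold the cohomology of this sheaf is singular cohomology, so (4) holds.

Condition (2) implies (3). For if no smooth function separates two distinct points, then a curve jumping between them violates Definition 2.2.

It remains to deduce (1) from either (3) or (4). After rescaling, a given germ is represented by a smooth function $f$ on $\{\|x\|<2\}$. Let $g$ be a smooth function on $X$ whose zero set is the closed unit ball. Cover $X\times\mathbb R$, with coordinates $(x,\lambda)$, by
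$$V_1=\{\|x\|<2\},\qquad V_2=\{\|x\|>1\}.$$
Glue the products $V_i\times\mathbb R/\mathbb Z$ by
$$\theta_2=\theta_1+\lambda f(x)/g(x).$$
This gives a principal circle bundle $M$. It is topologically trivial, as continuous partitions of unity exist. It is an $X$-manifold, since $X\times\mathbb R^2\cong X$.

We claim that $M$ has a $1$-form $\omega$ with non-zero integral round the fibre over the origin. Under (4) there is a closed one. Under (3), choose a smooth function $F$ which is not constant on that fibre, and take $\omega=(\partial_\theta F)\,dF$.

Average $\omega$ over the circle action. In the $i$th trivialisation it then has the form
$$\omega=a\,d\theta_i+b_i\,d\lambda+(\text{terms in }dx).$$
Restrict the coefficients to $\lambda=0$. Then $a$ is a smooth function on $X$ with $a(0)\ne0$, and on the overlap
$$b_1=b_2+af/g .$$
So $af-gb_1$ and $-gb_2$ glue to a smooth function $G$ on $X$, and $G=af$ on the unit ball. Choose a smooth $\tau\colon\mathbb R\to\mathbb R$ with $\tau(t)=1/t$ near $a(0)$. Then $\tau(a)G$ is a global smooth function which agrees with $f$ near $0$. ∎

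**Remark 6.5.** Let $f$ be the function of Theorem B, suitably rescaled. The transition function $e^{f/g}$ defines a smooth real line bundle over $E\times Z$, and this bundle is not smoothly trivial. Indeed, the logarithm of a nowhere vanishing section would give functions with $b_1=b_2+f/g$, and the last step above would then extend $f$.

## 7. Classical Model Spaces

The spaces $C[0,1]$, $\ell^p$, and $L^p$ all satisfy the isomorphism hypotheses of Theorem C. By Remark 2.3, all five conditions of that theorem hold for $C[0,1]$, although it has no smooth bump function. They also hold for $\ell^p$ and $L^p$ when $p$ is an even integer.

We have not decided the remaining values of $p$. Our counterexample lives on $\ell^{3/2}\times Z$, and the second factor is essential to the argument, since it records the dependence of $e^{i\langle x,\xi\rangle}$ on $\xi$. Theorem C reduces both of our opening questions for $\ell^p$ and $L^p$ to a single local one: does every germ of a smooth real function on these spaces extend?
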